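\documentclass[british,a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{babel,amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}

\title{Geodesic triangles in random planar maps and L\'evy maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
What is the shape of a random triangle on a random surface? The joint law of the distances between three vertices of a planar map is known for quadrangulations and a few other special models. We determine it for arbitrary face degrees, of any parity. The answer is a triple difference of squared linearisation coefficients of the orthogonal polynomials whose moments count maps with a boundary. We deduce that, in the L\'evy regime of Kortchemski and Marzouk, the three-point function of Boltzmann maps converges without extracting a subsequence, and we express its limit in terms of the Laplace exponent. For the stable carpets and gaskets, with a free volume, it takes a closed form.
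\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The aim of this paper is to compute the joint law of the three distances between three random vertices of a planar map with arbitrary face degrees, and to pass to the limit in the regimes which lead to stable maps and L\'evy maps. The computation rests on an exact enumeration of polygons with geodesic sides, which also gives the joint law of many distances between boundary points of a disc.

\subsection{Motivation and literature}

\paragraph*{L\'evy maps.}
Large random planar maps with small faces converge to the Brownian sphere~\cite{LG13,Mie13}. Heavy-tailed face degrees lead instead to the stable carpets and gaskets, obtained along subsequences by Le~Gall \& Miermont~\cite{LGM11} and identified by Curien, Miermont \& Riera~\cite{CMR25}. Kortchemski \& Marzouk~\cite{KM24}, building on~\cite{Mar22}, associate \emph{L\'evy maps} with general L\'evy processes with no negative jump. They define them as subsequential limits and compute their fractal dimensions. Their coding by labelled looptrees records the distances to \emph{one} distinguished point, and these are the distances whose convergence they prove without extraction. The three sides of a triangle form the simplest observable which escapes this coding.

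\paragraph*{Two points.}
The law of the distance between two points was predicted by Ambj{\o}rn \& Watabiki~\cite{AW95} and computed for several families of maps by Bouttier, Di~Francesco \& Guitter~\cite{BDG03}. Bouttier \& Guitter~\cite{BG12} then solved the problem for all face degrees. They showed that the two-point function is given by the coefficients of the continued fraction of the series counting maps with a boundary, that is, by the recurrence coefficients of a family of orthogonal polynomials.

\paragraph*{Three points.}
Bouttier \& Guitter~\cite{BG08} found the three-point function of quadrangulations, and hence that of the Brownian sphere. They use Miermont's bijection~\cite{Mie09} to write recursive equations, for which they exhibit solutions in product form. Fusy \& Guitter~\cite{FG14} treated general maps and bipartite maps, with no control on the individual face degrees. For arbitrary bipartite weights, Bouttier, Guitter \& Miermont~\cite{BGM22} used geodesic diangles and triangles to count maps with three tight boundaries, without prescribing their mutual distances. We know of no earlier three-point formula for general face weights, nor of any for stable or L\'evy maps.

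\subsection{Main results}

\subsubsection*{Background on discs and orthogonal polynomials}

Our maps are finite, connected and drawn on the oriented sphere. Loops, multiple edges and faces of odd degree are allowed, and $d$ denotes the graph distance. Given formal variables $g_1,g_2,\dots$, the weight $\wt(M)$ of a map is the product of $g_{\deg f}$ over its faces $f$. A \emph{disc} is a rooted map whose root face, called the outer face, is left out of this product. Its contour need not be simple. Let $W_\ell$ be the total weight of the discs with outer degree $\ell$, where $W_0=1$ accounts for the map with no edge. These series are classical, see~\cite{BDG04,BG12} or, in the bipartite case, \cite[Chapter~3]{Cur23}:
\begin{equation}\label{eq:disc}
W_\ell=\int_0^1 [z^0]\,(z+S+R/z)^\ell \dd\tau ,
\end{equation}
where the series $R=R(\tau)$ and $S=S(\tau)$ solve
\[
R=\tau+\sum_{k\ge1} g_k\,[z^{-1}](z+S+R/z)^{k-1},
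\qquad
S=\sum_{k\ge1} g_k\,[z^{0}](z+S+R/z)^{k-1}.
\]
Define a linear form on polynomials by $\Lin(\zeta^\ell)=W_\ell$. Let $(P_a)_{a\ge0}$ be its monic orthogonal polynomials, and set $h_a=\Lin(P_a^2)$. Their existence and uniqueness will come out of the proofs. They are given in terms of the $W_\ell$'s by the usual Hankel determinants.

\subsubsection*{The three-point function}

A \emph{tri-pointed map} is an unrooted map with three distinct labelled vertices $x,y,z$, considered up to isomorphism. As in~\cite{BG08}, we describe their distances by the Gromov products $s,t,u\ge0$, defined by
\[
d(x,y)=s+t,\qquad d(x,z)=s+u,\qquad d(y,z)=t+u .
\]
These three numbers either all lie in $\Z$ or all lie in $\Z+\frac12$. Let $G(s,t,u)$ be the total weight of the tri-pointed maps with given Gromov products. It vanishes when an argument is negative.

\begin{thm}\label{thm:three}
For all $s,t,u\ge0$, all in $\Z$ or all in $\Z+\frac12$, we have
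\begin{equation}\label{eq:three}
\ind{s\in\Z}+\sum_{i,j,k\ge0}G(s-i,t-j,u-k)
=\frac{\Lin(P_{s+t}\,P_{s+u}\,P_{t+u})^2}{h_{s+t}\,h_{s+u}\,h_{t+u}} .
\end{equation}
\end{thm}

The series $G$ is recovered by taking a finite difference in each variable. Extracting a coefficient then gives the exact law of the three distances in a uniform map with any prescribed face degrees. For example, \eqref{eq:three} gives $G(1,1,0)=g_4+6g_4^2+\cdots$ and $G(1,1,1)=3g_4^2+\cdots$ for quadrangulations, and $G(\frac12,\frac12,\frac12)=g_3^2+11g_3^4+\cdots$ for triangulations. These terms can be confirmed by listing the maps with at most four vertices.

The polynomials appear for a geometric reason. A \emph{polygon} is a disc whose contour, read from the root, is divided into $k\ge2$ consecutive \emph{sides}, possibly of length zero. The division points are its \emph{corners}. A side is \emph{geodesic} if its length is the distance between its ends in the polygon.

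\begin{thm}\label{thm:polygon}
The total weight of the polygons whose sides are all geodesic, with lengths $a_1,\dots,a_k$, equals $\Lin(P_{a_1}\cdots P_{a_k})$.
\end{thm}

\subsubsection*{The L\'evy regime}

Let us now consider bipartite maps with numerical weights: $g_{2k}=q_k\ge0$ and $g_{2k-1}=0$. We assume that $q$ is admissible, meaning that the equation $Z=1+\sum_k\binom{2k-1}{k}q_kZ^k$ has a positive solution, and we let $Z$ be the smallest one. Then
\[
\varphi(v)=\frac1Z\Bigl(1+\sum_{k\ge1}\binom{2k-1}{k}q_k(Zv)^k\Bigr)
\]
is the generating function of a probability with mean at most $1$. Shifted by $-1$, this is the step law of the random walk which codes the maps in~\cite[Section~3]{KM24}.

Let $\psi$ be the Laplace exponent of a L\'evy process with no negative jump and infinite variation, with $\psi'(0+)\ge0$. The last condition can always be arranged by exponential tilting, which does not affect the excursions of fixed duration used in~\cite{KM24}. Take admissible weights $q^{(n)}$, with associated $Z_n$ and $\varphi_n$, and a sequence $r_n\to\infty$ such that
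\begin{equation}\label{eq:hyp}
\psi_n(\lambda):=n\Bigl(\varphi_n\Bigl(1-\frac{\lambda}{r_n}\Bigr)-1+\frac{\lambda}{r_n}\Bigr)\longrightarrow\psi(\lambda)
\qquad\text{for every }\lambda\ge0 .
\end{equation}
This is the usual condition for the coding walk, sped up by $n$ and divided by $r_n$, to converge to the L\'evy process. For $\mu\ge0$, define a measure on $[0,\infty)^3$ by
\[
\Pi_n^\mu=\frac{r_nZ_n}{n}\sum_{(M,x,y,z)}\wt(M)\,\e^{-\mu Z_n|V(M)|/n}\;\delta_{(s,t,u)/\sqrt{2r_n}},
\]
where the sum runs over tri-pointed maps and $V(M)$ is the vertex set. Distances are scaled as in~\cite{KM24}. The other constants make $\Pi^\mu_n$ the discrete counterpart of the It\^o excursion measure weighted by $\sigma\e^{-\mu\sigma}$, where $\sigma$ is the duration.

The limit is described by the weight
\[
w_\psi(\omega)=\omega^2\int_0^1\psi'\bigl(\tfrac12(1-v^2)\omega^2\bigr)\dd v .
\]
For $a>0$, let $\B_a$ be the space of even real continuous functions $f\in L^2(\R)$ whose Fourier transform is supported in $[-a,a]$ and such that $\|f\|^2=\int_0^\infty f^2w_\psi$ is finite. We shall see that it is a Hilbert space with a reproducing kernel $K_a$. Finally let $\psi_\mu(\lambda)=\psi(\psi^{-1}(\mu)+\lambda)-\mu$.

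\begin{thm}\label{thm:levy}
There is a unique Radon measure $\Pi_\psi$ on $[0,\infty)^3$ whose distribution function $F(s,t,u)=\Pi_\psi([0,s]\times[0,t]\times[0,u])$ satisfies, for all $a,b,c>0$,
\begin{equation}\label{eq:levy}
\int_{\Delta(a,b,c)}F(s,t,u)\dd s\dd t\dd u
=\pi\int_0^\infty\!\!\int_0^\infty (K_aK_bK_c)(\omega,\omega')\,w_\psi(\omega)\,w_\psi(\omega')\dd\omega\dd\omega',
\end{equation}
where $\Delta(a,b,c)=\{s,t,u\ge0:\ s+t\le a,\ s+u\le b,\ t+u\le c\}$. Under~\eqref{eq:hyp}, if $\mu_n\ge0$ and $\mu_n\to\mu$, then $\Pi_n^{\mu_n}$ converges vaguely to $\Pi_{\psi_\mu}$.
\end{thm}

Thus $F$ is $2\pi$ times the derivative $\partial_a\partial_b\partial_c$ of the double integral, in the sense of distributions. Since $\mu$ is arbitrary, the theorem gives the joint limit of the volume and the three distances. No subsequence is extracted, and the L\'evy process may have both a Gaussian part and jumps.

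\subsubsection*{Stable maps}

Let $(\mathcal S_\alpha,D,\mathrm{Vol})$ be the $\alpha$-stable carpet or gasket of~\cite{CMR25}, which has unit volume. Let $\mathbf s,\mathbf t,\mathbf u$ be the Gromov products of three independent points with law $\mathrm{Vol}$.

\begin{thm}\label{thm:stable}
Let $\alpha\in(1,2)$ and $\psi(\lambda)=\lambda^\alpha$. For every $\mu\ge0$,
\begin{equation}\label{eq:mixture}
\Pi_{\psi_\mu}=\int_0^\infty\frac{\sigma^{-1/\alpha}\,\e^{-\mu\sigma}}{\alpha\,\Gamma(1-1/\alpha)}\;
\P\bigl(\sigma^{1/(2\alpha)}(\mathbf s,\mathbf t,\mathbf u)\in\cdot\,\bigr)\dd\sigma .
\end{equation}
For $\mu=0$ and $s,t,u>0$, the distribution function of this measure is
\begin{equation}\label{eq:closed}
F(s,t,u)=\frac{2^{\alpha-1}\,\Gamma(2\alpha)}{\alpha\,\Gamma(\alpha)^4}
\Bigl(\frac1s+\frac1t+\frac1u-\frac1{s+t+u}\Bigr)^{2-2\alpha}.
\end{equation}
\end{thm}

By Laplace inversion, \eqref{eq:levy} and~\eqref{eq:mixture} characterise the law of $(\mathbf s,\mathbf t,\mathbf u)$. Integrating over $\sigma$ in~\eqref{eq:mixture} with $\mu=0$ also yields an explicit identity at unit volume:
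\[
\E\Bigl[\min\Bigl(\frac s{\mathbf s},\frac t{\mathbf t},\frac u{\mathbf u}\Bigr)^{2\alpha-2}\Bigr]
=(\alpha-1)\,\Gamma(1-1/\alpha)\,F(s,t,u).
\]

\subsubsection*{Main techniques and difference with previous work}

We solve no recursive equation, and the proofs of Theorems~\ref{thm:three} and~\ref{thm:polygon} use no labelled tree. Cutting along leftmost geodesics is the standard method of slices~\cite{BG12,LG13}. For one geodesic side facing one free side it underlies the continued fraction of~\cite{BG12}. Our observation is that all the sides of a polygon can be straightened independently, each time through the same triangular change of basis. Orthogonality then expresses that two geodesics with the same ends have the same length.

The idea that a tri-pointed map consists of two triangles comes from~\cite{BG08,BGM22}, where the triangles carry mixed conditions on their sides. Ours are plain geodesic triangles. Gluing two of them overcounts, because geodesics are not unique. We remove the overcounting one seam at a time, and each seam costs one factor $h_a$. The step which closes the sphere is in the spirit of Viennot's factorisation of heaps of pieces~\cite{Vie86}.

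In the L\'evy regime, self-similarity is replaced by the concavity of $\psi_n'$, which gives a uniform doubling bound for the measure of orthogonality. Christoffel--Darboux kernels then converge by a variational argument. The link between such limits and spaces of entire functions is classical, see e.g.~\cite{Lub09}.

\subsection{Open questions and plan}

Theorem~\ref{thm:levy} gives a Laplace transform in the volume. We pass to a fixed volume only in the stable case, and we neither use nor prove the uniqueness of general L\'evy maps as metric spaces. Our method does not give the six distances between four points, because geodesics with distinct ends may cross. Already for a quadrilateral, it gives the law of either diagonal but not their joint law.

Section~\ref{sec:polygons} proves Theorem~\ref{thm:polygon}, and Section~\ref{sec:sphere} deduces Theorem~\ref{thm:three}. Section~\ref{sec:levy} is devoted to the L\'evy regime and Section~\ref{sec:stable} to stable maps.

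\section{Polygons with geodesic sides}\label{sec:polygons}

We describe the basic surgery in Section~\ref{ssec:cut} and apply it in Section~\ref{ssec:OP}. We identify a corner with its vertex when speaking of distances, and we call \emph{sector} the angle between two consecutive edges around a vertex. A side of a polygon is \emph{strict} if it is the only geodesic path between its ends.

\subsection{Cutting along a geodesic}\label{ssec:cut}

Thicken slightly the vertices and edges of a polygon. Together with the inner faces they form a closed topological disc, even if the contour has pinch points or bridges. We draw the corners as distinct points on its boundary. A simple path $\gamma$ between the vertices of two corners, possibly of length zero, extends to a chord. Cutting along this chord produces two polygons. Each receives a copy of $\gamma$ as a new side, and every other vertex, edge or inner face goes to exactly one of them. Conversely, two sides of equal length in two polygons can be glued, provided both are simple paths. These operations are inverse to each other and preserve weights.

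We shall also use the following remark. If the contour runs along a simple path and immediately returns along the same edges, then this path is \emph{dangling}: its vertices, except perhaps the first, carry no other edge. Indeed, its last vertex is a leaf, and one can remove it and iterate. In particular, a digon whose two sides are the same geodesic is reduced to that path.

\begin{lem}\label{lem:cut}
Fix two corners $x,y$, and number the two arcs of the contour between them in either order. There is a weight-preserving bijection between the polygons with $d(x,y)=a$ and the pairs $(Q_1,Q_2)$, where $Q_i$ is bounded by the $i$'th arc and a new side of length $a$, which is strict in $Q_1$ and geodesic in $Q_2$. Both pieces embed isometrically in the original polygon.
\end{lem}

\begin{proof}
Cutting along a geodesic from $x$ to $y$ gives two pieces with a geodesic new side. Conversely, glue two pieces along geodesic sides. Any excursion of a path into one piece can be replaced by a portion of the seam, without increasing the length. Hence both pieces embed isometrically and the seam is a geodesic.

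It remains to show that exactly one geodesic $\gamma$ from $x$ to $y$ is strict in $Q_1$. Say that $Q_1$ lies on the left of $\gamma$. At each vertex $v\ne y$ of $\gamma$, the other edges are split into left and right ones by the edge leaving $v$ and the direction of arrival, which for $v=x$ is the corner itself. Call an edge at $v$ \emph{descending} if it leads to a vertex closer to $y$. By isometry, this notion is the same in $Q_1$ and in the whole polygon. A second geodesic in $Q_1$ would first leave $\gamma$ through a descending left edge, and any such edge extends to a second geodesic in $Q_1$. Thus $\gamma$ is strict in $Q_1$ if and only if it leaves each vertex through the leftmost descending edge. This rule defines a unique geodesic.
\end{proof}

\subsection{Orthogonal polynomials}\label{ssec:OP}

Let $A(\ell,a)$ be the total weight of the digons whose first side has length $\ell$ and whose second side is strict with length $a$. It vanishes for $a>\ell$. For $a=\ell$ the two sides coincide, so $A(\ell,\ell)=1$. We may therefore \emph{define} monic polynomials $P_a$ of degree $a$ by
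\begin{equation}\label{eq:basis}
\zeta^\ell=\sum_{a\le\ell}A(\ell,a)\,P_a(\zeta),\qquad \ell\ge0 .
\end{equation}
The next proof shows that they are those of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:polygon}]
Let $T_j(a_1,\dots,a_j;\ell_{j+1},\dots,\ell_k)$ be the total weight of the polygons with these side lengths whose first $j$ sides are geodesic. We claim that it equals
\[
\Lin\bigl(P_{a_1}\cdots P_{a_j}\,\zeta^{\ell_{j+1}+\dots+\ell_k}\bigr).
\]
For $j=0$ this is the definition of $\Lin$. Apply Lemma~\ref{lem:cut} to the ends of the side $j+1$, taking this side as the first arc. By isometry, the first $j$ sides are geodesic in the polygon if and only if they are so in $Q_2$. Hence
\[
T_j(a_1,\dots,a_j;\ell,\ell_{j+2},\dots)=\sum_{a\le \ell}A(\ell,a)\,T_{j+1}(a_1,\dots,a_j,a;\ell_{j+2},\dots).
\]
Since $A$ is unitriangular, comparison with~\eqref{eq:basis} proves the claim by induction on $j$.

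Two geodesic sides of a digon have the same length, so $\Lin(P_aP_b)=0$ for $a\ne b$. Moreover $h_a=\Lin(P_a^2)$ counts digons with two geodesic sides of length $a$. Its constant term is $1$, given by the path, so it is invertible. Therefore the $P_a$'s are the unique monic orthogonal polynomials of $\Lin$.
\end{proof}

From now on we write $T(a,b,c)=\Lin(P_aP_bP_c)$ for the weight of geodesic triangles.

\begin{lem}\label{lem:strict}
Consider a class of polygons defined by prescribing the side lengths and some distances between corners, in which a given side is geodesic with length $a$. Requiring this one side to be strict divides the total weight by $h_a$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:cut} to the ends of this side, now taking it as the second arc. Then $Q_2$ is any digon with two geodesic sides of length $a$. The piece $Q_1$ has the same distances between corners as the original polygon, so it is any member of the class in which the side is strict.
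\end{proof}

As a consequence, the distances along non-crossing chords of a disc have an explicit joint law.

\begin{cor}\label{cor:chords}
Fix a triangulation of a convex $k$-gon, with $k\ge3$, and an integer $d_e\ge0$ for each of its sides and diagonals $e$. The polygons with side lengths $(\ell_e)$ in which the ends of each $e$ are at distance $d_e$ have total weight
\[
\prod_{\text{sides }e}\frac{\Lin(\zeta^{\ell_e}P_{d_e})}{h_{d_e}}\;
\prod_{\text{diagonals }e}\frac1{h_{d_e}}\;
\prod_{\text{triangles }\{e,e',e''\}}T(d_e,d_{e'},d_{e''}).
\]
\end{cor}

\begin{proof}
Straighten the sides as in the proof of Theorem~\ref{thm:polygon}. This preserves the distances between corners and produces the factors $A(\ell_e,d_e)$, which equal $\Lin(\zeta^{\ell_e}P_{d_e})/h_{d_e}$ by~\eqref{eq:basis}. If $k\ge4$, cut along a diagonal $e$ by Lemma~\ref{lem:cut}. Each remaining constraint bears on a single piece. By Lemma~\ref{lem:strict}, the strictness in $Q_1$ amounts to a factor $1/h_{d_e}$. We conclude by induction on $k$.
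\end{proof}

\section{From triangles to the sphere}\label{sec:sphere}

A \emph{pointed digon} is a digon with two geodesic sides, corners $x$ and $y$, and a marked vertex $z$. Let $\mathcal D(a,b,c)$ be the total weight of those with
\[
d(x,y)=a,\qquad d(x,z)=b,\qquad d(y,z)=c .
\]
Let $\widehat G(a,b,c)$ be the total weight of the tri-pointed maps with the same distances. Both series vanish if an argument is negative. This section establishes the following two identities, for all integers $a,b,c\ge0$.

\begin{prop}\label{prop:slit}
We have $\displaystyle\sum_{k\ge0}\mathcal D(a,b-k,c-k)=\frac{T(a,b,c)^2}{h_b\,h_c}$.
\end{prop}

\begin{prop}\label{prop:close}
We have $\displaystyle\frac{\mathcal D(a,b,c)}{h_a}=\ind{b+c=a}+\sum_{i,j\ge0}\widehat G(a-i-j,b-i,c-j)$.
\end{prop}

They are proved in Sections~\ref{ssec:slit} and~\ref{ssec:close}. Let us first derive the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
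Take $(a,b,c)=(s+t,s+u,t+u)$ and insert the second identity into the first. This gives
\[
\frac{T(a,b,c)^2}{h_ah_bh_c}=\sum_{k=0}^{\min(b,c)}\ind{b+c-2k=a}+\sum_{i,j,k\ge0}\widehat G(a-i-j,b-i-k,c-j-k).
\]
The first sum equals $\ind{u\in\Z}=\ind{s\in\Z}$. The general term of the second one is $G(s-i,t-j,u-k)$.
\end{proof}

\subsection{Slitting a pointed digon}\label{ssec:slit}

\begin{proof}[Proof of Proposition~\ref{prop:slit}]
Consider the quadrilaterals with corners $x_1,z,x_2,y$, in this order, and geodesic sides of lengths $b,b,a,a$, such that $d(z,y)=c$. Let $\sigma_i$ be the side from $z$ to $x_i$. By Corollary~\ref{cor:chords} their total weight is $T(a,b,c)^2/h_c$. By Lemma~\ref{lem:strict}, those in which $\sigma_1$ is strict have total weight $T(a,b,c)^2/(h_bh_c)$. We decompose the latter in two steps.

\smallskip
\textsc{Step 1: removing a dangling path.}
The sides $\sigma_1$ and $\sigma_2$ are geodesics from $z$, so they can only meet after the same number of steps. Let $k$ be the largest such number. Following $\sigma_2$ for $k$ steps and then $\sigma_1$ gives a geodesic from $z$ to $x_1$. By strictness, the two sides share their first $k$ edges, which therefore form a dangling path. The corner $y$ can touch this path only at its base. Removing the path leaves a quadrilateral of the same kind with parameters $(a,b-k,c-k)$, in which $\sigma_1$ and $\sigma_2$ meet only at $z$. Call such a quadrilateral \emph{open}. The operation is reversible, so it suffices to show that the open quadrilaterals with parameters $(a,b,c)$ have total weight $\mathcal D(a,b,c)$.

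\smallskip
\textsc{Step 2: zipping.}
For $b=0$ there is nothing to prove. For $a=0<b$ both families are empty. Let then $a,b\ge1$. Take a digon $D$ with a marked vertex $z$ and a simple path $\gamma$ of length $b$ from the corner $x$ to $z$. Slitting along $\gamma$ duplicates its edges and its vertices other than $z$. This gives a quadrilateral $Q$ whose sides $\sigma_1,\sigma_2$ are simple and meet only at $z$. Zipping these two sides is the inverse operation.

If $\gamma$ is geodesic in $D$, then both its copies are geodesic in $Q$. Conversely, suppose they are geodesic in $Q$. The function $d_Q(z,\cdot)$ takes equal values at identified vertices, so it descends to a $1$-Lipschitz function on $D$. Since zipping cannot increase distances, we get
\[
d_D(z,\cdot)=d_Q(z,\cdot),
\]
and in particular $\gamma$ is geodesic in $D$. Next, take a geodesic from $x$ to $y$ in $D$ and replace its portion up to its last visit to $\gamma$ by a portion of $\gamma$. The resulting geodesic lifts to $Q$, so
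\[
d_D(x,y)=\min\{d_Q(x_1,y),d_Q(x_2,y)\}.
\]
Hence the two sides of length $a$ are geodesic in $D$ if and only if both are geodesic in $Q$.

Finally, say that $\sigma_1$ carries the edges lying on the left of $\gamma$, travelled from $x$ to $z$. Exactly as in Lemma~\ref{lem:cut}, the side $\sigma_1$ is strict if and only if $\gamma$ always takes the leftmost edge leading closer to $z$. There is a unique such $\gamma$, and slitting along it is the required bijection.
\end{proof}

\subsection{Closing the sphere}\label{ssec:close}

A map without boundary has no corner from which to start a leftmost geodesic. We use the third point to select a geodesic instead.

Let $x\ne y$ be two vertices of a map. This includes the case of a digon with geodesic sides, whose outer face is for the moment viewed as an ordinary face. Let $\Lambda$ be the union of all the geodesics from $x$ to $y$, oriented from $x$ to $y$. Its directed paths from $x$ to $y$ are exactly these geodesics. The following properties are classical for bipolar orientations~\cite{FOR95}. We include a proof, because $x$ and $y$ need not share a face.

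\begin{lem}\label{lem:bipolar}
Around every vertex $v\notin\{x,y\}$ of $\Lambda$, the incoming edges are consecutive. The contour of every face of $\Lambda$ consists of two directed paths with the same ends.
\end{lem}

\begin{proof}
Suppose that two incoming and two outgoing edges alternate around $v$. Extend the incoming ones backwards until they first meet. This gives a cycle through $v$ which separates the two outgoing edges, and whose other vertices are closer to $x$ than $v$ is. But both outgoing edges extend to $y$ through vertices farther from $x$ than $v$ is, a contradiction.

Now count the sectors of $\Lambda$ bounded by two outgoing edges. Their number is the outdegree at $x$, zero at $y$, and the outdegree minus one elsewhere. The total is the number of edges of $\Lambda$ minus its number of vertices plus $2$, which is its number of faces. Each face has at least one such sector, at a vertex of its contour closest to $x$. So it has exactly one, which proves the second claim.
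\end{proof}

At each vertex $v\notin\{x,y\}$ of $\Lambda$ there is thus a unique sector of $\Lambda$ which is bounded by an incoming and an outgoing edge and lies on the right of the geodesics through $v$. We call it the \emph{right sector}, and we call its two edges \emph{rightmost}.

Given a vertex $z\notin\{x,y\}$ of the map, we define a geodesic $\gamma_z$ from $x$ to $y$ as follows. First choose a \emph{base}. If $z\in\Lambda$, the base is $z$. Otherwise $z$ lies inside a face of $\Lambda$, and the base is an edge of $\Lambda$ with this face on its right. Then extend the base forwards along rightmost outgoing edges and backwards along rightmost incoming edges. By Lemma~\ref{lem:bipolar}, the edges with a given face on their right form a directed path, two consecutive edges of which bound a right sector. So $\gamma_z$ does not depend on the choice of the base.

We draw digons with $x$ at the bottom and $y$ at the top, so that they have a left side and a right side. The outer face is a face of $\Lambda$ containing no vertex, and the right side uses only rightmost edges at its inner vertices. A pointed digon with $z\notin\{x,y\}$ is \emph{reduced} if $\gamma_z$ is its left side.

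\begin{proof}[Proof of Proposition~\ref{prop:close}]
If $b=0$ or $c=0$, then $z$ is $x$ or $y$, so $\mathcal D(a,b,c)=h_a\ind{b+c=a}$, and all the terms $\widehat G$ vanish. If $a=0<b$, both sides of the identity vanish. Assume henceforth that $a,b,c\ge1$.

\smallskip
\textsc{Step 1: the reduced digons have total weight $\mathcal D(a,b,c)/h_a$.}
Cut a digon $D$ with geodesic sides along any geodesic from $x$ to $y$, and let $D'$ be the right piece. It embeds isometrically, so $\Lambda(D')=\Lambda(D)\cap D'$. The right sectors at the vertices of $D'$ are the same in $D'$ and in $D$, and the inner faces of $\Lambda(D')$ are faces of $\Lambda(D)$. Hence, for a vertex $z$ of $D'$, the geodesic $\gamma_z$ is the same in $D'$ and in $D$.

Now cut a pointed digon along $\gamma_z$. The vertex $z$ belongs to the right piece, which is then reduced. Conversely, if any digon with geodesic sides of length $a$ is glued on the left of a reduced digon, then the seam is $\gamma_z$. This bijection preserves the three distances, and the left pieces have total weight $h_a$.

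\smallskip
\textsc{Step 2: removing two dangling paths.}
Suppose that the two sides of a reduced digon meet at a vertex $v\notin\{x,y\}$. Then the digon is the union of a lower and an upper digon which share only $v$. If $z$ lies in the upper one, possibly at $v$, then so does the base. Below $v$, the path $\gamma_z$ then follows rightmost incoming edges, hence the right side. As $\gamma_z$ is also the left side, the lower digon is a path. Symmetrically, if $z$ lies in the lower digon, then the upper one is a path.

If $z$ is a common vertex of the two sides, the whole digon is therefore a path. This case contributes $\ind{b+c=a}$. Otherwise the digon consists of a path of some length $i$, then a reduced digon whose sides meet only at their ends, then a path of some length $j$. We call the middle piece \emph{primitive}. Its three distances are $(a-i-j,b-i,c-j)$. Conversely, attaching two paths to a primitive digon gives a reduced digon.

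\smallskip
\textsc{Step 3: primitive digons are tri-pointed maps.}
Let $(M,x,y,z)$ be a tri-pointed map and $\gamma$ any geodesic from $x$ to $y$. Slitting along $\gamma$ gives a digon $D$ with geodesic sides which meet only at their ends. Its inner faces are the faces of $M$. Its left side is the copy of $\gamma$ which carries the edges lying on the right of $\gamma$. If $z\in\gamma$, we mark its copy on the left side. Conversely, every digon with geodesic sides meeting only at their ends, and with at least three vertices, can be zipped into a map.

As in the previous proof, the functions $d_D(x,\cdot)$ and $d_D(y,\cdot)$ agree at identified vertices, so they equal $d_M(x,\cdot)$ and $d_M(y,\cdot)$. Thus the seam is a geodesic, the three distances are preserved, and $\Lambda(D)$ is the preimage of $\Lambda(M)$. The faces of $\Lambda(M)$ are the inner faces of $\Lambda(D)$, and the right sectors along $\gamma$ become the right sectors along the left side of $D$. Consequently $\gamma=\gamma_z$ in $M$ if and only if $D$ is reduced.

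In a primitive digon, $z$ is not on the right side, since $z\in\Lambda$ forces $z$ to be on the left side. So every primitive digon arises from our marking convention. Slitting along $\gamma_z$ is therefore a weight-preserving bijection from tri-pointed maps to primitive digons with the same three distances. The three steps together give the claim.
\end{proof}

Note that an automorphism of a tri-pointed map preserves $\gamma_z$. It thus fixes an oriented edge and is trivial.

\section{Scaling limits in the L\'evy regime}\label{sec:levy}

We identify the measure of orthogonality in Section~\ref{ssec:measure}, study its Christoffel--Darboux kernels in Section~\ref{ssec:kernels}, and prove Theorem~\ref{thm:levy} in Section~\ref{ssec:proof}.

\subsection{The measure of orthogonality}\label{ssec:measure}

\begin{lem}\label{lem:rho}
For admissible bipartite weights, we have $\Lin(P)=\int_0^\pi P(2\sqrt Z\cos\theta)\,\rho(\mathrm d\theta)$, where
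\begin{equation}\label{eq:rho}
\rho(\mathrm d\theta)=\frac{2Z}{\pi}\,\sin^2\theta\;\Bigl(\int_0^1\bigl(1-\varphi'(1-(1-v^2)\sin^2\theta)\bigr)\dd v\Bigr)\dd\theta .
\end{equation}
If $p_j$ is the orthonormal polynomial of degree $j$ in $\cos\theta$ for $\rho$, then for all integers $s,t,u\ge0$,
\begin{equation}\label{eq:numerical}
1+\sum_{s'\le s,\ t'\le t,\ u'\le u}G(s',t',u')=\Bigl(\int_0^\pi p_{s+t}\,p_{s+u}\,p_{t+u}\dd\rho\Bigr)^2 .
\end{equation}
\end{lem}

\begin{proof}
In~\eqref{eq:disc} we have $S=0$, and $R(\tau)$ is the smallest solution of $R=\tau+Z\varphi(R/Z)-1$. The substitution $R=Z\xi$ gives $\mathrm d\tau=Z(1-\varphi'(\xi))\dd\xi$, so
\[
W_{2\ell}=Z\int_0^1\binom{2\ell}{\ell}(Z\xi)^\ell\,(1-\varphi'(\xi))\dd\xi,
\qquad W_{2\ell+1}=0 .
\]
Now $\binom{2\ell}{\ell}(\xi/4)^\ell$ is the moment of order $2\ell$ of the density $\pi^{-1}(\xi-\eta^2)^{-1/2}$ on $\{\eta^2<\xi\}$. Setting $\eta=\cos\theta$ and $\xi=1-(1-v^2)\sin^2\theta$ yields~\eqref{eq:rho}.

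All the $W_\ell$'s are finite, hence so are the series of Section~\ref{sec:polygons}. Once its denominator is cleared, \eqref{eq:three} is an identity between series with nonnegative coefficients. It can thus be evaluated at our weights, which gives~\eqref{eq:numerical}.
\end{proof}

Assume~\eqref{eq:hyp} and set $m=m_n=\sqrt{2r_n}$ and $I_n=[0,\pi m/2]$. On $[0,r_n]$, the function
\[
\psi_n'(\lambda)=\frac n{r_n}\bigl(1-\varphi_n'(1-\lambda/r_n)\bigr)
\]
is nonnegative, nondecreasing and concave. It converges to $\psi'$ locally uniformly on $(0,\infty)$, by convexity of $\psi_n$. Also $n/Z_n=\psi_n(r_n)\ge(r_n-\lambda)\psi_n'(\lambda)$, and $\psi'$ is unbounded because the variation is infinite. Therefore
\begin{equation}\label{eq:small}
r_nZ_n/n\longrightarrow0 .
\end{equation}
Define an even and $\pi m$-periodic function on $\R$ by
\[
w_n(\omega)=\eta^2\int_0^1\psi_n'\bigl(\tfrac12(1-v^2)\eta^2\bigr)\dd v,
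\qquad\text{where }\eta=m\sin(\omega/m).
\]
It converges pointwise to $w_\psi$. Under the change of variable $\theta=\omega/m$, twice the restriction of $\rho$ to $[0,\pi/2]$ becomes
\begin{equation}\label{eq:kappa}
\kappa_n\,w_n(\omega)\dd\omega\quad\text{on }I_n,\qquad\text{where }\kappa_n=\frac{2Z_n}{\pi n m}.
\end{equation}

Below, $C$ denotes finite constants which do not depend on $n$, taken large enough. By concavity, $\psi_n'(\lambda)/\lambda$ is nonincreasing. So $w_n/\eta^2$ is nondecreasing and $w_n/\eta^4$ is nonincreasing on $I_n$. It follows that
\begin{equation}\label{eq:doubling}
w_n(\omega)\le w_n(\omega')\le(\omega'/\omega)^4\,w_n(\omega)\qquad\text{for }0<\omega\le\omega'\le\pi m/2 .
\end{equation}
Let $\langle\omega\rangle$ be the maximum of $1$ and the distance from $\omega$ to $\pi m\Z$, and put $\widetilde w_n(\omega)=w_n(\langle\omega\rangle)$. Since $\langle\cdot\rangle$ is $1$-Lipschitz and $\eta\ge2\omega/\pi$ on $I_n$, we have for all $\omega,\omega'\in\R$,
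\begin{equation}\label{eq:moderate}
C^{-1}\langle\omega\rangle^2\le\widetilde w_n(\omega)\le C\langle\omega\rangle^4
\qquad\text{and}\qquad
\widetilde w_n(\omega)\le(1+|\omega-\omega'|)^4\,\widetilde w_n(\omega').
\end{equation}
The same bounds hold for $w_\psi$, with $\langle\omega\rangle=\max(1,|\omega|)$.

\subsection{Convergence of the kernels}\label{ssec:kernels}

For $a>0$ and $\epsilon\in\{0,1\}$, let $\B_{n,a}^\epsilon$ be the span of the functions $\cos(j\omega/m)$ with $0\le j\le am$ and $j\equiv\epsilon\bmod 2$. Equip it with the norm given by $\|f\|_n^2=\int_{I_n}f^2w_n$. Since $\rho$ is invariant under $\theta\mapsto\pi-\theta$, the polynomial $p_j$ has the parity of $j$. By~\eqref{eq:kappa}, the functions $\sqrt{\kappa_n}\,p_j(\cos(\omega/m))$, for the same indices $j$, form an orthonormal basis. The reproducing kernel is thus
\[
K_{n,a}^\epsilon(\omega,\omega')=\kappa_n\sum_{j\le am,\ j\equiv\epsilon}p_j(\cos(\omega/m))\,p_j(\cos(\omega'/m)).
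\]

\begin{lem}\label{lem:kernel}
Fix $a>0$. The space $\B_a$ is a Hilbert space with a reproducing kernel $K_a$. For both values of $\epsilon$, the kernels $K_{n,a}^\epsilon$ converge pointwise to $K_a$, and $K_{n,a}^\epsilon(\omega,\omega)\le C/\widetilde w_n(\omega)$.
\end{lem}

\begin{proof}
\textsc{Step 1: a pointwise bound.}
Choose a Schwartz function $\chi$ whose Fourier transform equals $1$ on $[-a,a]$. Any $f\in\B_{n,a}^\epsilon$ satisfies $f=f*\chi$, and $f^2$ is even and $\pi m$-periodic. The Cauchy--Schwarz inequality and~\eqref{eq:moderate} give
\[
(f^2\widetilde w_n)(\omega)\le\|\chi\|_1\int_\R (f^2\widetilde w_n)(\omega')\,(1+|\omega-\omega'|)^4\,|\chi(\omega-\omega')|\dd\omega'
\le C_0\int_{I_n}f^2\widetilde w_n ,
\]
where the last step folds $\R$ onto $I_n$, and $C_0\ge1$ does not depend on $n$. With $\delta=1/(2C_0)$, the interval $[0,\delta]$ therefore carries at most half of the last integral. On the rest of $I_n$ we have $\widetilde w_n\le\delta^{-4}w_n$ by~\eqref{eq:doubling}. Hence
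\begin{equation}\label{eq:pointwise}
\sup_\R f^2\widetilde w_n\le C_0\int_{I_n}f^2\widetilde w_n\le C\|f\|_n^2 ,
\end{equation}
which is the announced bound on the kernel. The same argument on $[0,\infty)$ shows that the norm of $\B_a$ dominates both the uniform norm and the norm of $L^2(\R)$. So $\B_a$ is complete and evaluations are continuous.

\smallskip
\textsc{Step 2: compactness.}
Let $f_n\in\B_{n,a}^\epsilon$ have bounded norms. By~\eqref{eq:pointwise} these trigonometric polynomials are uniformly bounded on $\R$, so $|f_n(z)|\le C\e^{a|\operatorname{Im}z|}$ on $\mathbb C$. By Montel's theorem, a subsequence converges locally uniformly to an even entire function $f$ obeying the same bound. Fatou's lemma gives $\|f\|\le\liminf\|f_n\|_n$ along this subsequence. Then $f\in L^2(\R)$, and $f\in\B_a$ by the Paley--Wiener theorem.

\smallskip
\textsc{Step 3: approximation.}
Let $f\in\B_a$ be a Schwartz function and set $f_n(\omega)=\sum_{k\in\Z}(-1)^{\epsilon k}f(\omega+k\pi m)$. By Poisson summation, $f_n\in\B_{n,a}^\epsilon$. On $I_n$ we have $|f_n-f|\le Cm^{-10}$. With~\eqref{eq:moderate}, we infer that $f_n\to f$ pointwise and $\|f_n\|_n\to\|f\|$.

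Such functions $f$ are dense in $\B_a$. Indeed, fix an even real Schwartz function $\vartheta$ with $\vartheta(0)=1$ and spectrum in $[-a,a]$. Any $f\in\B_a$ has bounded derivatives of all orders, so $f((1-\delta)\omega)\vartheta(\delta\omega)$ is a Schwartz function of $\B_a$ for $\delta\in(0,1)$. It converges to $f$ in $\B_a$ as $\delta\to0$. This is because the dilations are uniformly bounded on $L^2(w_\psi)$ by~\eqref{eq:doubling}, and converge to the identity on continuous functions with compact support.

\smallskip
\textsc{Step 4: conclusion.}
Fix $\omega'$. The function $k_n=K_{n,a}^\epsilon(\cdot,\omega')$ minimises $J_n(f)=\|f\|_n^2-2f(\omega')$, and its norm is bounded by Step~1. Let $k\in\B_a$ be a subsequential limit given by Step~2, and let $J(f)=\|f\|^2-2f(\omega')$. For $f$ and $f_n$ as in Step~3, we have
\[
J(k)\le\liminf J_n(k_n)\le\lim J_n(f_n)=J(f).
\]
By density, $k$ is the unique minimiser of $J$ on $\B_a$, namely $K_a(\cdot,\omega')$.
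\end{proof}

\begin{lem}\label{lem:triple}
For all $a,b,c>0$ and $\epsilon_1,\epsilon_2,\epsilon_3\in\{0,1\}$, the integral
\[
\int_{I_n}\int_{I_n}\bigl(K_{n,a}^{\epsilon_1}K_{n,b}^{\epsilon_2}K_{n,c}^{\epsilon_3}\bigr)(\omega,\omega')\,w_n(\omega)\,w_n(\omega')\dd\omega\dd\omega'
\]
converges to the double integral in~\eqref{eq:levy}, and the latter is absolutely convergent.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:kernel} and~\eqref{eq:moderate}, each kernel is bounded in absolute value by $C/(\langle\omega\rangle\langle\omega'\rangle)$. So dominated convergence applies on any square $[0,L]^2$. By symmetry it remains to bound the contribution of the region $\omega\ge\max(L,\omega')$, for $L\ge2$. The Cauchy--Schwarz inequality and the reproducing property give
\[
w_n(\omega')\int_{I_n}\bigl|K_{n,b}^{\epsilon_2}K_{n,c}^{\epsilon_3}\bigr|(\omega,\omega')\,w_n(\omega)\dd\omega
\le w_n(\omega')\sqrt{K_{n,b}^{\epsilon_2}(\omega',\omega')\,K_{n,c}^{\epsilon_3}(\omega',\omega')}\le C .
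\]
Using the pointwise bound for the first kernel, the integral of the absolute value over this region is at most
\[
C\int_0^\infty\frac{\mathrm d\omega'}{\max(1,\omega')\max(L,\omega')}\le C\,\frac{\log L}{L},
\]
uniformly in $n$. By Fatou's lemma the same bound holds for the limit.
\end{proof}

\subsection{Proof of the limit theorem}\label{ssec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:levy}]
\textsc{Step 1: uniqueness.}
The left-hand side of~\eqref{eq:levy} is the distribution function of the image of the measure $F\dd s\dd t\dd u$ under the injective map $(s,t,u)\mapsto(s+t,s+u,t+u)$. It determines $F$ almost everywhere, hence everywhere by right-continuity.

\smallskip
\textsc{Step 2: the case $\mu_n=0$.}
Sum~\eqref{eq:numerical} over the integer points of $\Delta(am,bm,cm)$. On the right we obtain the sum of $(\int p_{j_1}p_{j_2}p_{j_3}\dd\rho)^2$ over $j_1\le am$, $j_2\le bm$ and $j_3\le cm$, since the terms which violate the parity condition or a triangle inequality vanish. Split this sum according to the four triples of parities with an even sum. By~\eqref{eq:kappa}, each part is $\kappa_n^{-1}$ times one of the integrals of Lemma~\ref{lem:triple}. Moreover
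\[
\frac{r_nZ_n}{n\,m^3}\cdot\frac{4}{\kappa_n}=\pi .
\]
After multiplication by $r_nZ_n/(nm^3)$, our sum thus converges to the right-hand side of~\eqref{eq:levy}.

On the left, the same normalised sum equals $\int U_n\dd\bigl(\Pi_n^0+\frac{r_nZ_n}{n}\delta_0\bigr)$. Here $U_n(\xi)$ is $m^{-3}$ times the number of points of $m^{-1}\Z^3$ in $\Delta(a,b,c)$ which dominate $\xi$ coordinatewise. These functions vanish outside $\Delta(a,b,c)$. They converge uniformly to the continuous function
\[
U(\xi)=\operatorname{Leb}\{\xi'\in\Delta(a,b,c):\xi'\ge\xi\}.
\]
Taking $a,b,c$ large shows that the measures $\Pi_n^0$ are uniformly bounded on compact sets. By~\eqref{eq:small}, for every vague subsequential limit $\Pi$, the integral $\int U\dd\Pi$ equals the right-hand side of~\eqref{eq:levy}. By Fubini's theorem it also equals the left-hand side, with $F$ the distribution function of $\Pi$. Step~1 then shows that $\Pi_n^0$ converges, to a measure $\Pi_\psi$ satisfying~\eqref{eq:levy}.

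This proves existence as well. Indeed, every $\psi$ is a limit as in~\eqref{eq:hyp}: one can take $\varphi_n(v)=v+\psi(r_n(1-v))/n$, with $r_n\to\infty$ so slowly that $\psi'(r_n)\le n/r_n$. This is a probability generating function with mean at most $1$, and it corresponds to admissible weights with $Z_n=1/\varphi_n(0)$.

\smallskip
\textsc{Step 3: the general case.}
Let $y_n=\exp(-\mu_nZ_n/n)$, which tends to $1$ by~\eqref{eq:small}. Euler's formula reads $|V(M)|=2+\sum_f(\frac12\deg f-1)$. So $y_n^{|V(M)|}\wt(M)$ is $y_n^2$ times the weight of $M$ for the sequence $\widetilde q_k=y_n^{k-1}q^{(n)}_k$.

Let $\Phi_n\in[0,r_n)$ solve $\psi_n(\Phi_n)=n(1-y_n)/Z_n$. The right-hand side tends to $\mu$, so $\Phi_n\to\psi^{-1}(\mu)$. Put $v_n=1-\Phi_n/r_n$, so that $Z_n(\varphi_n(v_n)-v_n)=1-y_n$. Substituting in the definitions shows that $\widetilde q$ is admissible, with
\[
\widetilde Z_n=Z_nv_n/y_n,\qquad \widetilde\varphi_n'(v)=\varphi_n'(v_nv),\qquad
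\widetilde\psi_n'(\lambda)=\psi_n'(\Phi_n+v_n\lambda).
\]
Hence $\widetilde Z_n\sim Z_n$ and $\widetilde\psi_n\to\psi_\mu$. It remains to apply Step~2 to $\widetilde q$.
\end{proof}

\section{Application to stable maps}\label{sec:stable}

For $\alpha\in(1,2]$, consider the weights for which
\begin{equation}\label{eq:explicit}
\varphi(v)=v+\frac{(1-v)^\alpha}{\alpha},\qquad\text{so that }Z=\alpha .
\end{equation}
For $\alpha<2$ this is the example of Budd \& Curien~\cite[Section~6]{BC17}, and $\alpha=2$ gives critical quadrangulations. The three-point function of these maps is a product already at the discrete level. We write $(x)_k=x(x+1)\cdots(x+k-1)$.

\begin{prop}\label{prop:gegenbauer}
For the weights~\eqref{eq:explicit} and integers $s,t,u\ge0$, the quantity~\eqref{eq:numerical} equals
\begin{equation}\label{eq:gegenbauer}
\biggl(\frac{(2\alpha)_{s+t+u}}{(\alpha+1)_{s+t+u}}\,\frac{(\alpha)_s(\alpha)_t(\alpha)_u}{s!\,t!\,u!}\biggr)^2
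\prod_{j\in(s+t,\,s+u,\,t+u)}\frac{(j+\alpha)\,j!}{\alpha\,(2\alpha)_j}.
\end{equation}
\end{prop}

\begin{proof}
Here $1-\varphi'(1-\xi)=\xi^{\alpha-1}$, so by~\eqref{eq:rho} the probability $\rho$ is proportional to $\sin^{2\alpha}\theta\dd\theta$. Its orthogonal polynomials are the Gegenbauer polynomials $C_j=C_j^{(\alpha)}$. Dougall's formula~\cite[Section~6.8]{AAR99} states that $\int C_{s+t}C_{s+u}C_{t+u}\dd\rho$ is the expression which is squared in~\eqref{eq:gegenbauer}. Its special case $t=u=0$ gives $\int C_j^2\dd\rho=\alpha(2\alpha)_j/((j+\alpha)j!)$.
\end{proof}

For $\alpha=2$, this is the formula of~\cite{BG08} at the critical point.

We shall use~\cite[Theorem~1.1]{CMR25}. For the weights~\eqref{eq:explicit} with $\alpha<2$, the constant $\mathfrak s_{\mathbf q}$ of that paper equals $2^\alpha$, and the theorem reads as follows. Let $M_N$ be a rooted Boltzmann map conditioned to have $N$ vertices, with its uniform probability on vertices and its distances divided by $(2N^{1/\alpha})^{1/2}$. Then $M_N$ converges in law to $(\mathcal S_\alpha,D,\mathrm{Vol})$ for the Gromov--Hausdorff--Prokhorov topology. In particular, the rescaled Gromov products of three distinct uniform vertices converge in law to $(\mathbf s,\mathbf t,\mathbf u)$.

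\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Take the weights~\eqref{eq:explicit} for every $n$, and $r_n=(n/\alpha)^{1/\alpha}$. Then $\psi_n(\lambda)=\lambda^\alpha$ and $r_nZ_n/n=r_n^{1-\alpha}$.

\smallskip
\textsc{Step 1: the closed form.}
As $s,t,u\to\infty$, Stirling's formula shows that~\eqref{eq:gegenbauer} is equivalent to
\[
\frac{\Gamma(2\alpha)}{\alpha\,\Gamma(\alpha)^4}\biggl(\frac{stu\,(s+t+u)}{(s+t)(s+u)(t+u)}\biggr)^{2\alpha-2}.
\]
The fraction in parentheses is the inverse of $1/s+1/t+1/u-1/(s+t+u)$. Scale $s,t,u$ by $\sqrt{2r_n}$ and multiply by $r_n^{1-\alpha}$. The distribution function of $\Pi_n^0$ then converges on $(0,\infty)^3$ to the continuous function~\eqref{eq:closed}. By Theorem~\ref{thm:levy}, this is the distribution function of $\Pi_\psi$.

\smallskip
\textsc{Step 2: the identity~\eqref{eq:mixture} for $\mu>0$.}
We use the bijection of~\cite{BDG04}, in the form recalled in~\cite[Sections~2.1 and~3]{KM24}. For $N\ge3$, the total weight of the rooted maps with one marked vertex, $N$ vertices and $k$ edges is $2Z$ times the probability that a Galton--Watson tree with offspring generating function $\varphi$ has $N-1$ leaves and $k$ edges. Let $\beta_j$ be the probability that this tree has $j$ leaves. The series $B(v)=\sum_j\beta_jv^j$ solves $B=\varphi(B)-(1-v)/\alpha$. Hence $B(v)=1-(1-v)^{1/\alpha}$ and
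\[
\beta_j\sim\frac{j^{-1-1/\alpha}}{\alpha\,\Gamma(1-1/\alpha)} .
\]
Let $E_N\ge N-1$ be the number of edges of $M_N$. On the event that the tree has $N-1$ leaves, its number of vertices is the time of the $(N-1)$'th negative step of the coding walk. Each step is negative with probability $1/\alpha$, so this time differs from $\alpha N$ by more than $\delta N$ with exponentially small probability, for any $\delta>0$. As $\beta_{N-1}$ decays polynomially, we deduce that $E_N/N\to\alpha$ in probability.

Let $\xi_N$ be the triple of Gromov products of three distinct uniform vertices of $M_N$. A tri-pointed map has no symmetry, so it has exactly twice as many rootings as edges. For $f$ continuous with compact support, we therefore have
\[
\int f\dd\Pi_n^\mu=r_n^{1-\alpha}\sum_{N\ge3}\e^{-\mu N/r_n^\alpha}\,(N-1)(N-2)\,\beta_{N-1}\;
\E\Bigl[\frac{\alpha}{E_N}\,f\Bigl(\frac{\xi_N}{\sqrt{2r_n}}\Bigr)\Bigr].
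\]
Write $N=\sigma r_n^\alpha$. For fixed $\sigma>0$, the triple $\xi_N/\sqrt{2r_n}$ converges in law to $\sigma^{1/(2\alpha)}(\mathbf s,\mathbf t,\mathbf u)$. The display is a Riemann sum in $\sigma$, dominated by $C\sigma^{-1/\alpha}\e^{-\mu\sigma}$, so it converges to the integral of $f$ against the right-hand side of~\eqref{eq:mixture}. By Theorem~\ref{thm:levy} it also converges to $\int f\dd\Pi_{\psi_\mu}$.

\smallskip
\textsc{Step 3: the case $\mu=0$.}
Let $f\ge0$ be continuous with compact support. By Theorem~\ref{thm:levy} and a diagonal argument, we may choose $\mu_n\downarrow0$ so slowly that $\int f\dd\Pi_n^{\mu_n}-\int f\dd\Pi_{\psi_{\mu_n}}\to0$. The first term converges to $\int f\dd\Pi_\psi$, again by Theorem~\ref{thm:levy}. By Step~2 and monotone convergence, the second term converges to the integral of $f$ against the right-hand side of~\eqref{eq:mixture} with $\mu=0$. This completes the proof.
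\end{proof}

\end{document}
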